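\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[shortlabels]{enumitem}
\setlist{leftmargin=*}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\def\TT{\mathbf{T}}
\def\Ran{\mathbb{R}_{\mathrm{an}}}
\def\Dc{\check D}
\def\ws{\mathrm{ws}}
\def\td{\operatorname{tr.deg}}

\begin{document}

\title[O-minimal flows and mixed Shimura varieties]{O-minimal flows and the Ax--Lindemann--Weierstrass theorem for commutative groups and mixed Shimura varieties}
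\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi\colon D\to S$ be the exponential map of a commutative complex algebraic group, or the uniformization of a mixed Shimura variety. We describe the Zariski closure of $\pi(X)$ for every set $X$ definable in an o-minimal expansion of the real field. Nothing further is assumed about $X$ or about the structure. The description follows from an Ax--Lindemann--Weierstrass theorem with definable coefficients. We also prove the corresponding Ax--Schanuel inequality. No point counting is used.
\end{abstract}

\section{Introduction}

Let $\pi\colon \CC^n\to S$ be the uniformization of an abelian variety. By a theorem of Ax \cite{ax1,ax2}, the image under $\pi$ of an irreducible algebraic set is Zariski dense in a coset of an abelian subvariety. This is the Ax--Lindemann--Weierstrass theorem (ALW). Ullmo and Yafaev \cite{flow} asked what remains of it for a set $X$ that is only definable in an o-minimal structure. For structures expanding $\Ran$, they showed that if $X$ is an unbounded connected real analytic manifold, then the Zariski closure of $\pi(X)$ contains a dense set of cosets of positive dimension. They treated general $X$ when the structure also has analytic stratifications. Peterzil and Starchenko \cite{note} removed the Pila--Wilkie theorem from the proof. Their argument applies to analytic $X$ and any commutative algebraic group, provided the structure defines $\pi$ on a large enough domain, and it yields the full ALW for semi-abelian varieties. Later work on o-minimal flows \cite{tori,nil,ds} is about Euclidean closures in quotients of commutative or nilpotent groups.

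For pure and mixed Shimura varieties, ALW and the Ax--Schanuel theorem are known \cite{kuy,gao,mpt,gk,chiu}, and so is an analogue of ALW for entire curves \cite{hol,gia}. We know of no such result for general definable sets, and neither of the above methods seems to give one. The argument of \cite{note} needs the translations of $\CC^n$ to descend to $S$. Counting needs many lattice points, but for a cocompact lattice a curve that follows a geodesic ray meets only $O(\log T)$ fundamental domains of height at most $T$.

In this note we treat commutative groups and mixed Shimura varieties together, for all definable sets and all o-minimal structures.

\subsection{O-minimal statements of ALW}

Fix any o-minimal expansion $\CR$ of the real field. Throughout, $\pi\colon D\to S=\Gamma\backslash D$ is one of the following:
\begin{enumerate}[(a)]
\item the exponential map of a connected commutative algebraic group $S$ over $\CC$, with $D=\TT_S$ its Lie algebra;
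\item the uniformization of a connected mixed Shimura variety, with $\Gamma$ neat.
\end{enumerate}
In case (a), a \emph{weakly special} subvariety is a coset of a connected algebraic subgroup $B$, a \emph{quotient} is a map $S\to S/B$, and the only \emph{special subdomain} is $D$. The meaning of these words in case (b) is recalled in Section~\ref{sec:prelim}. A \emph{definable family} of subvarieties of $S$ is one cut out, in a projective embedding, by finitely many forms whose coefficients are definable functions of the parameter.

\begin{thm}[O-minimal ALW]\label{thm:alw}
Let $f\colon X\to D$ be a definable map, and $(V_x)_{x\in X}$ a definable family of subvarieties of $S$ with $\pi(f(x))\in V_x$ for all $x$. Then there is a definable family $(Y_x)_{x\in X}$ of weakly special subvarieties with
\[ \pi(f(x))\in Y_x\subseteq V_x\qquad\text{for all }x\in X. \]
\end{thm}

The map $\pi\circ f$ is usually not definable, and the content of the theorem is that the family $(Y_x)$ is. For instance, if no $V_x$ contains a weakly special subvariety of positive dimension, then $\pi\circ f$ must be definable. For Zariski closures we obtain the following.

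\begin{thm}[Zariski closures]\label{thm:closure}
Every definable $X\subseteq D$ is a finite union of definable sets $X'$ with the following property. There are a special subdomain $D_1\supseteq X'$, with uniformization $\pi_1\colon D_1\to S_1$, and a quotient $q\colon S_1\to S_2$, such that
\begin{enumerate}[(i)]
\item $q\circ\pi_1$ is definable on $X'$;
\item the Zariski closure of $\pi_1(X')$ is irreducible and is a union of fibres of $q$.
\end{enumerate}
If $X$ is a connected real analytic submanifold of $D$, one can take $X'=X$.
\end{thm}

The map $S_1\to S$ is finite, so this describes the closure of $\pi(X)$. By Lemma~\ref{lem:tame}, condition (i) implies that in the direction of $S_2$ the set $X'$ is covered by finitely many fundamental domains. In that direction no restriction is possible, since every irreducible subvariety of $S_2$ is the Zariski closure of the image of a small $\Ran$-definable manifold.

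Call $F\subseteq D$ a \emph{tame domain} if $\pi(F)=S$ and $\pi|_F$ is definable in some o-minimal structure, possibly unrelated to $\CR$.

\begin{cor}\label{cor:flows}
Let $X\subseteq D$ be definable.
\begin{enumerate}
\item In case (a), suppose $X$ is a connected real analytic submanifold, and let $B$ be the stabilizer of the Zariski closure of $\pi(X)$. Then $\pi$ is definable on $X$ modulo $B$. For every tame domain $F$ there is a finite $\Sigma\subseteq\Gamma$ with $X\subseteq \TT_B+\Sigma+F$.
\item In case (a) or (b), suppose $S$ is compact. For all large enough compact semialgebraic $C\subseteq D$, the Zariski closure of $\pi(X\setminus C)$ is the same, and each of its components is a union of weakly special subvarieties of positive dimension.
\end{enumerate}
\end{cor}

Part (1) gives \cite[Propositions 3.4 and 3.5]{note} without the assumption that $\CR$ defines $\pi|_F$. Part (2) frees the result of \cite{flow} on essential Zariski closures from both of its assumptions on the structure, and extends it to Shimura varieties. In particular, if $S$ is compact and its only weakly special subvarieties are points and $S$, then $\pi(X)$ is Zariski dense unless $X$ is relatively compact.

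In the analytic setting we need not even assume that the map to $D$ is definable. For a connected definable real analytic manifold $X\subseteq \RR^n$, let $K_X$ be the fraction field of the ring of definable real analytic functions $X\to\CC$.

\begin{thm}[O-minimal Ax--Schanuel]\label{thm:as}
Let $S$ be a semi-abelian or mixed Shimura variety. Let $z(x,t)$ be a germ of a real analytic map $X\times\RR^k\to D$ whose image lies in no proper special subdomain. Let $r$ be the generic rank over $\CC$ of $\partial z/\partial t_1,\dotsc,\partial z/\partial t_k$. Then there is a quotient $q\colon S\to S'$ such that $q(\pi(z))$ is algebraic over $K_X$ and
\[ \td_{K_X}K_X(z,\pi(z))\ \ge\ r+\dim S-\dim S'. \]
\end{thm}

When $X$ is a point this is the usual Ax--Schanuel theorem. If moreover $S$ is semi-abelian and $z$ parametrizes an algebraic variety, it is the full ALW of \cite{note}.

The proofs rest on the connection form of a flat principal bundle. Its use in transcendence theory is due to Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{bcfn}, who build on \cite{ax1}. Proposition~\ref{prop:const} is their argument, carried out over a differential field instead of $\CC$. For groups, this step is close to Ax's work and to Kolchin's Galois theory \cite{kol}. Related statements about subvarieties over function fields are proved by Pila and Scanlon \cite{psc} in another way. Working one type at a time is an idea from \cite{nil}. The main additional ingredient is in Section~\ref{sec:alw}: the definable functions near a type form a differential field, and uniqueness for differential equations can take the place of analytic continuation.

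\section{Preliminaries}\label{sec:prelim}

Definable means definable in $\CR$ with parameters; see \cite{vdd}. Quasi-projective complex varieties are viewed as semialgebraic sets.

In case (b) we follow the conventions of \cite{pink,gao}, allowing $\Gamma$ to be any neat arithmetic group. The group $\mathbf G$ of the datum is the generic Mumford--Tate group, $G=\mathbf G(\CC)$, and $D$ is a semialgebraic open subset of a $G$-orbit $\Dc$ in a flag variety. A \emph{special subdomain} $D_1\subseteq D$ is the domain of a connected subdatum, and $\pi(D_1)$ is a \emph{special subvariety}. Such a $D_1$ is a connected component of $D\cap\Dc_1$, where $\Dc_1$ is closed in $\Dc$. A \emph{quotient} $q\colon S\to S'$ is the morphism induced by $\mathbf G\to\mathbf G/\mathbf N$, where $\mathbf N$ is a normal $\mathbb Q$-subgroup and $S'$ is formed with the image of $\Gamma$. A \emph{weakly special} subvariety is the image in $S$ of a fibre of a quotient of $S_1$, for some $D_1$.

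In case (a) we put $G=\Dc=D$, a vector group acting on itself. In both cases quotients are smooth and surjective with irreducible fibres, they lift to semialgebraic holomorphic maps $D\to D'$, and a composite of quotients is a quotient. A semi-abelian or mixed Shimura variety has only countably many special subvarieties and quotients.

Let $\fg$ be the Lie algebra of $G$. Let $P=\Gamma\backslash(D\times G)$, for the diagonal action, and put
\[ \rho[z,g]=\pi(z)\in S,\qquad \beta[z,g]=g^{-1}z\in\Dc,\qquad \omega=g^{-1}dg. \]
The $\fg$-valued form $\omega$ satisfies $d\omega(v,v')=-[\omega(v),\omega(v')]$. Since $D$ is open in $\Dc$, the map
\begin{equation}\label{eq:frame}
(d\beta,\omega)\colon TP\to\beta^*T\Dc\oplus\fg
\end{equation}
is an isomorphism of bundles.

\begin{fact}\label{fact:alg}
$P$ has the structure of a smooth quasi-projective variety for which $\rho$, $\beta$ and $\omega$ are regular.
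\end{fact}

In case (a), $(\rho,\beta)$ identifies $P$ with $S\times D$, and $\omega=\rho^*\theta-d\beta$, where $\theta$ is the invariant $\TT_S$-valued form on $S$. In case (b), $P$ is the standard principal bundle. A faithful representation of $\mathbf G$ gives an admissible variation of mixed Hodge structure on $S$, and $P$ is its bundle of $G$-frames. The connection, the $G$-structure and the Hodge filtration are algebraic for Deligne's algebraic structure \cite{del}. See also \cite[\S4]{bcfn} and \cite[\S2]{chiu}.

\begin{fact}\label{fact:mon}
Let $S$ be semi-abelian or mixed Shimura, and $Y\subseteq S$ an irreducible subvariety. Let $\widetilde Y$ be a connected component of $\pi^{-1}(Y_{\mathrm{reg}})$, and $N$ the identity component of the Zariski closure in $G$ of the stabilizer of $\widetilde Y$ in $\Gamma$.
\begin{enumerate}
\item The radical of $N$ is unipotent.
\item There is a smallest weakly special $Y^\ws\supseteq Y$, and $\dim Y^\ws=\dim N{\cdot}z$ for all $z\in\widetilde Y$.
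\item If $Y$ lies in no proper special subvariety, then $Y^\ws$ is a fibre of a quotient of $S$.
\end{enumerate}
\end{fact}

For mixed Shimura varieties this is Andr\'e's monodromy theorem \cite[Theorem 1 and Corollary 2]{andre} together with \cite[Theorem 8.1]{gao}. For semi-abelian varieties, factor $Y_{\mathrm{reg}}\to S$ through the generalized Albanese map, which is surjective on $H_1$. It follows that $Y^\ws$ is a coset of a subgroup with Lie algebra $N$.

Let $K\supseteq\CC$ be a field. Finitely many $K$-varieties and morphisms are always defined over a finitely generated subalgebra $\CC[A]\subseteq K$. We call the variety $A$ a \emph{model}, and write $W_a$ for the fibre of $W$ over $a\in A$. We use freely that inclusions, smoothness, pure dimension, ranks of maps, closures of images and geometric irreducibility pass from $K$ to the fibres over \emph{general} $a$, that is, all $a$ in a dense Zariski open set. \emph{Very general} means outside a countable union of proper subvarieties.

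\begin{lem}\label{lem:tame}
If $X\subseteq D$ and $\pi|_X$ are definable, and $F$ is a tame domain, then finitely many $\Gamma$-translates of $F$ cover $X$.
\end{lem}
\begin{proof}
Partition $S$ into finitely many semialgebraic open simplices $\sigma$. The definable set $X\cap\pi^{-1}(\sigma)$ has finitely many connected components, and each lies in a single lift of $\sigma$. In the structure that defines $\pi|_F$, choose a definable section $s\colon\sigma\to F$, and cut $\sigma$ into finitely many connected sets on which $s$ is continuous. Over each of them a given lift of $\sigma$ is a translate of $s$.
\end{proof}

\section{Key observations}\label{sec:key}

If $w\in P(L)$ for a field $L\supseteq\CC$, and $\delta$ is a $\CC$-derivation of $L$, then $\delta w$ denotes the tangent vector $y\mapsto\delta(y(w))$ at $w$.

\begin{prop}\label{prop:const}
Let $\CC\subseteq K\subseteq L$ be fields, and $\Delta$ a set of $\CC$-derivations of $L$ that preserve $K$ and have common kernel $\CC$. Let $w\in P(L)$ satisfy $\omega(\delta w)=0$ for all $\delta\in\Delta$, and let $W\subseteq P_K$ be the Zariski closure of $w$ over $K$. Then there are a $\CC$-subspace $\fh\subseteq\fg$ and a smooth dense open $W^\circ\subseteq W$ such that $\omega$ maps each tangent space of $W^\circ$ onto the span of $\fh$.
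\end{prop}
\begin{proof}
Every $K$-derivation $K(w)\to L$ extends to $L$. Hence
\[ E=\omega(T_wW)=\{\omega(\epsilon w)\colon \epsilon\in\operatorname{Der}_K(L)\}\subseteq\fg\otimes L. \]
Let $\delta\in\Delta$ and $\epsilon\in\operatorname{Der}_K(L)$. The structure equation gives
\[ \delta(\omega(\epsilon w))-\epsilon(\omega(\delta w))-\omega([\delta,\epsilon]w)=-[\omega(\delta w),\omega(\epsilon w)], \]
so $\delta(\omega(\epsilon w))=\omega([\delta,\epsilon]w)$. As $\delta$ preserves $K$, the bracket $[\delta,\epsilon]$ vanishes on $K$. Thus $E$ is stable under $\delta$.

Fix a basis of $\fg$, and take the basis of $E$ in reduced echelon form. If $e$ is one of its vectors, then $\delta e\in E$ has all pivot entries zero, so $\delta e=0$. Therefore $E=\fh\otimes L$ with $\fh\subseteq\fg$. Since $w$ is a generic point of $W$, the proposition follows.
\end{proof}

The subspace $\fh$ need not be the Lie algebra of an algebraic group. The next lemma, a variant of the sparseness used in \cite{bcfn,chiu}, deals with this.

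\begin{lem}\label{lem:lie}
Let $H\subseteq G$ be a connected complex Lie subgroup with Lie algebra $\fh$ and Zariski closure $M$. Let $N\subseteq M$ be a connected algebraic subgroup with unipotent radical. Then $\dim \fh{\cdot}z\ge\dim N{\cdot}z$ for every $z\in\Dc$.
\end{lem}
\begin{proof}
Let $M_z$ be the stabilizer of $z$ in $M$, and write $\fm,\fm_z,\fn$ for the Lie algebras. We have $[\fm,\fm]\subseteq\fh$ by \cite[Corollary 7.9]{borel}. The group $M/[M,M]M_z$ is connected and commutative, so it is the product of a torus and a vector group $U$. The projection of $H$ to $U$ is a Zariski dense linear subspace, hence all of $U$. The image of $N$ lies in $U$, because $N$ has no nontrivial characters. So
\[ \dim(\fh+\fm_z)\ \ge\ \dim([\fm,\fm]+\fm_z)+\dim U\ \ge\ \dim(\fn+\fm_z). \]
Now subtract $\dim\fm_z$.
\end{proof}

\begin{prop}\label{prop:dim}
Let $S$ be semi-abelian or mixed Shimura. Let $W\subseteq P$ be a smooth irreducible locally closed subvariety with $\omega(T_wW)=\fh$ for all $w\in W$, and let $Y$ be the closure of $\rho(W)$. Then
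\[ \dim(\beta,\rho)(W)\ \ge\ \dim W-\dim\fh+\dim Y^\ws. \]
\end{prop}
\begin{proof}
We may assume $\rho(W)\subseteq Y_{\mathrm{reg}}$. On $W$ both $\omega$ and $d\omega$ take values in $\fh$, so $\fh$ is a Lie subalgebra by the structure equation. Let $H$ be the corresponding connected Lie subgroup.

Let $\widetilde W$ be a connected component of the preimage of $W$ in $D\times G$, and fix $(z,g)\in\widetilde W$. Since $\omega$ is $\fh$-valued on $\widetilde W$, the projection of $\widetilde W$ to $G$ lies in $gH$. Hence the stabilizer of $\widetilde W$ in $\Gamma$ lies in $gHg^{-1}$. The morphism $W\to Y_{\mathrm{reg}}$ is dominant, so the image of the fundamental group has finite index. Thus this stabilizer has finite index in that of the component $\widetilde Y$ containing $z$. The group $N$ of Fact~\ref{fact:mon} therefore lies in the Zariski closure of $gHg^{-1}$. With $y=g^{-1}z$, Lemma~\ref{lem:lie} gives
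\[ \dim\fh{\cdot}y\ \ge\ \dim N{\cdot}z=\dim Y^\ws. \]

Finally, let $v$ be tangent to $W$ at $[z,g]$, with $d\rho(v)=0$. Then $v$ is determined by $\omega(v)\in\fh$, and $d\beta(v)=-\omega(v){\cdot}y$. So the kernel of $d(\beta,\rho)|_W$ at this point has dimension at most $\dim\fh-\dim\fh{\cdot}y$. The inequality follows.
\end{proof}

The last observation is akin to the structure theorems of Ullmo \cite{ullmo} and Gao \cite{gao} for dense sets of weakly special subvarieties.

\begin{lem}\label{lem:quot}
Let $S$ be semi-abelian or mixed Shimura. Let $Y\subseteq S_K$ be irreducible over $K$ and contained in no proper special subvariety. For very general $a$ in a model, and each component $Y'$ of $Y_a$, the variety $(Y')^\ws$ is a fibre of a quotient $q$ with $\dim q(Y)=0$.
\end{lem}
\begin{proof}
A proper special subvariety meets $Y$ in dimension less than $\dim Y$, so it contains no component of $Y_a$ for general $a$. For a given quotient $q$ and general $a$, every component $Y'$ of $Y_a$ has $\dim q(Y')=\dim q(Y)$. These are countably many conditions on $a$. When they all hold, apply Fact~\ref{fact:mon}(3) to $Y'$.
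\end{proof}

\section{ALW for definable sets}\label{sec:alw}

Fix a definable map $f\colon X\to D$. A \emph{type} on $X$ is an ultrafilter $p$ of definable subsets of $X$, and \emph{almost all} $x$ means all $x$ in some member of $p$. By compactness, if we choose one member from each type, then finitely many of the chosen sets cover $X$.

Fix $p$. Among its members of least dimension $m$ there is a cell, which a coordinate projection identifies with an open subset of $\RR^m$. So we may assume that $X\subseteq\RR^m$ is open and that every member of $p$ has dimension $m$. By cell decomposition, each member then contains a connected open member on which any finitely many given definable functions are $C^1$.

Let $K$ be the field of definable functions $X\to\CC$, modulo equality for almost all $x$. It is algebraically closed, since the real-valued functions form a real closed field. The partial derivatives $\partial_1,\dotsc,\partial_m$ are derivations of $K$. A subvariety $V$ of $S_K$ or $P_K$ gives a definable family $V_x$ for almost all $x$, and conversely. For a model $A$ we have $V_x=V_{a(x)}$, where $a(x)\in A$ is definable and avoids any given proper subvariety for almost all $x$. So what holds for general $a$ holds for almost all $x$.

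\begin{prop}\label{prop:type}
There is a smallest subvariety $Y\subseteq S_K$ with $\pi(f(x))\in Y_x$ for almost all $x$. It is irreducible, and $Y_x$ is weakly special for almost all $x$.

If $f^{-1}(D_1)\notin p$ for every proper special subdomain $D_1$, then $Y$ is the fibre of a quotient $q\colon S\to S'$ over a point of $S'(K)$.
\end{prop}

\begin{proof}
View $f$ as a point of $\Dc(K)$, and put
\[ \Omega=\beta^{-1}(f)\subseteq P_K,\qquad u(x)=[f(x),1]\in\Omega_x. \]
The map $u$ need not be definable, but it solves a differential equation with coefficients in $K$. Indeed, by \eqref{eq:frame} there is a unique regular section $v_i$ of $TP_K|_\Omega$ with $\omega(v_i)=0$ and $d\beta(v_i)=\partial_if$, and $\partial_iu(x)=v_i(x,u(x))$ for almost all $x$.

Cover $P$ by finitely many affine open sets $P_\alpha$, each mapped by $\beta$ into an affine open subset of $\Dc$. For $Q\in K\otimes\CC[P_\alpha]$ let
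\[ \delta_iQ=(\partial_iQ)|_\Omega+dQ(v_i), \]
where $\partial_i$ acts on the coefficients. The ideal of $\Omega$ is locally generated by functions $y\circ\beta-y(f)$, with $y$ regular on an open subset of $\Dc$, and $\delta_i$ kills these. So $\delta_i$ is a derivation of the structure sheaf of $\Omega$ that extends $\partial_i$. By the chain rule,
\begin{equation}\label{eq:chain}
\partial_i\bigl(Q(x,u(x))\bigr)=(\delta_iQ)(x,u(x))
\end{equation}
at all $x$ in some open member of $p$ for which $u(x)\in P_\alpha$.

Call a closed subvariety $W\subseteq\Omega$ \emph{invariant} if its ideal sheaf is stable under the $\delta_i$. Recall that in characteristic $0$ the radical and the minimal primes of a differential ideal are differential ideals. Say that $W$ \emph{contains} $u$ if $u(x)\in W_x$ for almost all $x$, and \emph{avoids} $u$ if $u(x)\notin W_x$ for almost all $x$.

\begin{claim}\label{claim:dich}
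An invariant subvariety $W$ either contains $u$ or avoids $u$.
\end{claim}
\begin{proof}[Proof of Claim]
On each $P_\alpha$ choose generators $Q_j$ of the ideal of $W$, and write $\delta_iQ_j=\sum_l\lambda_{ijl}Q_l$ on $\Omega$. Take a connected open $C\in p$ on which $f$ and all the coefficients involved are $C^1$, and on which these finitely many identities and \eqref{eq:chain} hold. On the open set $C\cap u^{-1}(P_\alpha)$, the functions $Q_j(x,u(x))$ solve a homogeneous linear system with continuous coefficients. If they all vanish at a point, they vanish near it, by uniqueness along line segments. So $\{x\in C\colon u(x)\in W_x\}$ is both open and closed in $C$.
\end{proof}

By Noetherianity there is a smallest closed $W\subseteq\Omega$ containing $u$.

\begin{claim}\label{claim:const}
$W$ is invariant and irreducible, and the common kernel of the $\delta_i$ on $L=K(W)$ is $\CC$.
\end{claim}
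\begin{proof}[Proof of Claim]
Suppose $Q$ vanishes on $W\cap P_\alpha$. By \eqref{eq:chain}, the closed set $(\Omega\setminus P_\alpha)\cup\{\delta_iQ=0\}$ contains $u$, and hence contains $W$. So $W$ is invariant. Its components are then invariant, and they cannot all avoid $u$. By Claim~\ref{claim:dich} one of them contains $u$, so $W$ is irreducible.

Let $c\in L$ be killed by all $\delta_i$. The functions $e$ on $W$ for which $ec$ is regular form a sheaf of differential ideals. Its zero set $W'$ is a proper invariant subvariety of $W$, so it avoids $u$. As $c$ is regular off $W'$, the function $c(x,u(x))$ is defined on a connected open member of $p$. By \eqref{eq:chain} its derivatives vanish on such a member, so it equals some $c_0\in\CC$ there. The closed set $W'\cup\{c=c_0\}$ now contains $u$, and therefore $c=c_0$.
\end{proof}

Let $Y$ be the closure of $\rho(W)$. It is irreducible, and by the minimality of $W$ it is the smallest subvariety with $\pi(f(x))\in Y_x$ for almost all $x$.

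The generic point $w\in P(L)$ of $W$ satisfies $\omega(\delta_iw)=\omega(v_i)=0$. Let $\fh$ and $W^\circ$ be given by Proposition~\ref{prop:const}. For general $a$ in a model, $W^\circ_a$ is smooth and irreducible, $\omega$ maps its tangent spaces onto $\fh$, the map $\beta$ is constant on it, and $\rho(W^\circ_a)$ is dense in $Y_a$.

In case (a), $\rho$ identifies $W_a^\circ$ with an open subset of $Y_a$, and $\omega$ with $\theta$. So near a general point, $Y_a$ is a coset of $\exp\fh$. Being irreducible, $Y_a$ is stable under $\exp(v)$ for all small $v\in\fh$. The Lie algebra of its stabilizer thus contains $\fh$, and $\dim\fh=\dim Y_a$. Hence $Y_a$ is a coset of the connected algebraic group $B$ with Lie algebra $\fh$. Since $B$ does not depend on $a$, the variety $Y$ is a fibre of $S\to S/B$. This finishes case (a).

In case (b), $\beta$ is constant on $W^\circ_a$ and $\dim W^\circ_a\geq\dim\fh$, so Proposition~\ref{prop:dim} gives $\dim Y_a\ge\dim Y_a^\ws$. Hence $Y_a$ is weakly special for general $a$.

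It remains to prove the last assertion in case (b). We first check that, under its hypothesis, $Y$ lies in no proper special subvariety $\pi(D_1)$. Suppose it does. In the Pl\"ucker embedding, all the translates $\gamma\Dc_1$ are cut out in $\Dc$ by forms of one degree $d$. Let $I(x)$ be the space of forms of degree $d$ that vanish at $f(x')$ for all $x'$ near $x$. It is definable in $x$, and $I(x)\subseteq I(x')$ for $x'$ near $x$. Take a connected open $C\in p$ on which $f$ is continuous, $\dim I(x)$ is constant, and $\pi(f(x))\in\pi(D_1)$. Then $I(x)$ is constant on $C$. By Baire's theorem, some $f^{-1}(\gamma D_1)$ with $\gamma\in\Gamma$ has an interior point in $C$. It follows that $f(C)\subseteq\gamma\Dc_1$. As $f(C)$ is connected, $f(C)\subseteq\gamma D_1$, contrary to the hypothesis.

Now Lemma~\ref{lem:quot} gives a quotient $q$ that maps $Y$ to a point and has fibres of dimension $\dim Y_a^\ws=\dim Y$. So $Y$ is a fibre of $q$.
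\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alw}]
For each type $p$, the family $(V_x)$ defines a subvariety of $S_K$, which contains $Y$. So on some member of $p$ the $Y_x$ are weakly special and $\pi(f(x))\in Y_x\subseteq V_x$. Finitely many such members cover $X$. Make them disjoint and glue the families.
\end{proof}

\begin{lem}\label{lem:local}
Suppose $f^{-1}(D_1)\notin p$ for every proper special subdomain $D_1$. Then there are $X'\in p$ and a quotient $q$ such that $q\circ\pi\circ f$ is definable on $X'$, and the Zariski closure $Z$ of $\pi(f(X'))$ is irreducible and a union of fibres of $q$.
\end{lem}
\begin{proof}
Take $Y$ and $q$ from Proposition~\ref{prop:type}, and choose $X'\in p$ with $Z$ minimal. Then $Y\subseteq Z_K$, and shrinking $X'$ within $p$ does not change $Z$. So we may assume that for all $x\in X'$ the fibre of $q$ through $\pi(f(x))$ is $Y_x$, and that it lies in $Z$. In particular $q\circ\pi\circ f$ is definable on $X'$. Some component of $Z$ contains the irreducible variety $Y$, and by minimality that component is $Z$.

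Let $Z'$ be the closure of $q(Z)$. The map $q^{-1}(Z')\to Z'$ is smooth, so it sends $q^{-1}(Z')\setminus Z$ to a Zariski open subset of $Z'$. This subset misses the dense set $q(\pi(f(X')))$, so it is empty. Thus $Z=q^{-1}(Z')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
Given a type $p$ on $X$, take a special subdomain $D_1$ of least dimension with $X\cap D_1\in p$. Apply Lemma~\ref{lem:local} to $\pi_1$ and the inclusion $X\cap D_1\to D_1$. By compactness this proves the first assertion.

Now let $X$ be a connected real analytic submanifold. We may assume that it lies in no proper special subdomain. The closure $Z$ of $\pi(X)$ is irreducible, by analytic continuation. Choose a quotient $q\colon S\to S'$, with $\dim S'$ minimal, such that $Z$ is a union of fibres of $q$. Since $q$ is open and surjective, $q(Z)$ is closed. Let $f\colon X\to D'$ be the restriction to $X$ of the lift of $q$.

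Let $p$ be a type all of whose members have interior in $X$. The preimage in $D$ of a proper special subdomain of $D'$ is a proper special subdomain. So by analytic continuation Lemma~\ref{lem:local} applies to $f$ and $p$, and the Zariski closure that appears there is $q(Z)$. We get a quotient $q'$ of $S'$ such that $Z$ is a union of fibres of $q'\circ q$, and $q'\circ q\circ\pi$ is definable on a member of $p$. By the choice of $q$, the fibres of $q'$ are points. Hence $q\circ\pi$ is definable on a member of $p$.

Every other type has a member with empty interior. By compactness, $q\circ\pi$ is definable on a dense definable subset of $X$. Being continuous, it is definable on $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flows}]
(1) Theorem~\ref{thm:closure} gives a connected subgroup $B_0\subseteq B$ such that $\pi$ is definable on $X$ modulo $B_0$. Apply Lemma~\ref{lem:tame} to $S/B_0$ and the images of $X$ and $F$ in $D/\TT_{B_0}$.

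(2) By Noetherianity the closure of $\pi(X\setminus C)$ is a fixed variety $Z$ once $C$ is large. For such a $C$, cover $X\setminus C$ by pieces as in Theorem~\ref{thm:closure}. If the quotient attached to a piece has points as fibres, then $\pi$ is definable on that piece. As $S$ is compact, there is a compact tame domain, so such a piece is relatively compact by Lemma~\ref{lem:tame}. After enlarging $C$ to contain these pieces, we see that $Z$ is the union of the closures of the images of the others. Each of these closures is irreducible and is a union of weakly special subvarieties of positive dimension.
\end{proof}

\section{Ax--Schanuel over the definable functions}\label{sec:as}

\begin{proof}[Proof of Theorem~\ref{thm:as}]
Write $K=K_X$. Among the coordinates of $\RR^n$ choose $x_1,\dotsc,x_m$ that form a chart of $X$ at the base point of the germ. Let $L$ be the fraction field of the ring of germs of complex-valued analytic functions of $(x,t)$. Since $X$ is connected, $K$ embeds in $L$.

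Let $\Delta$ consist of the $\partial/\partial x_i$ and the $\partial/\partial t_j$. Their common kernel is $\CC$, and the $\partial/\partial t_j$ vanish on $K$. The $\partial/\partial x_i$ preserve $K$. Indeed, let $\eta=dx_1\wedge\dots\wedge dx_m$, and for a definable analytic function $\varphi$ on $X$ let $\eta_i$ be obtained by replacing $dx_i$ with $d\varphi$. For the induced metric on $X$, extended bilinearly, we have $\partial\varphi/\partial x_i=\langle\eta_i,\eta\rangle/\langle\eta,\eta\rangle$. This is a ratio of definable analytic functions on $X$.

The point $w=[z,1]\in P(L)$ satisfies $\omega(\delta w)=0$ for all $\delta\in\Delta$. Take $W$, $W^\circ$ and $\fh$ from Proposition~\ref{prop:const}. The vectors $\partial w/\partial t_j$ lie in $T_wW\cap\ker\omega$, and their images under $d\beta$ span a space of dimension $r$. Hence
\[ \dim W-\dim\fh\ge r. \]

Let $V$ and $Y$ be the closures of $(\beta,\rho)(W)$ and $\rho(W)$. Then $\dim V=\td_KK(z,\pi(z))$, and $Y$ is the closure of $\pi(z)$ over $K$. By the hypothesis on $z$ and analytic continuation, $Y$ lies in no proper special subvariety. Shrink $W^\circ$ so that $\rho$ has constant rank on it. Take a very general $a$ in a model, and a component $W'$ of $W_a^\circ$. The closure of $\rho(W')$ is a component $Y'$ of $Y_a$, and Proposition~\ref{prop:dim} gives
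\[ \dim V=\dim V_a\ \ge\ \dim(\beta,\rho)(W')\ \ge\ r+\dim (Y')^\ws. \]
By Lemma~\ref{lem:quot}, $(Y')^\ws$ is a fibre of a quotient $q\colon S\to S'$ with $\dim q(Y)=0$. So $q(\pi(z))$ is algebraic over $K$, and $\dim(Y')^\ws=\dim S-\dim S'$.
\end{proof}

\begin{rem}
The proof works with $K_X$ replaced by any field of meromorphic germs in $x$ that contains $\CC$ and is closed under the $\partial/\partial x_i$. If $k=0$ and $z$ is the germ of a definable analytic map on $X$, then $z$ is a $K_X$-point, and the inequality is an equality: the Zariski closure of $\pi(z)$ over $K_X$ is a finite union of fibres of $q$.
\end{rem}

\end{document}
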